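\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{enumerate}
\usepackage[colorlinks]{hyperref}

\newcommand{\sA}{\mathsf A}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\curv}{\operatorname{curv}}
\newcommand{\Coker}{\operatorname{Coker}}
\newcommand{\bw}{{\textstyle\bigwedge}}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\BN}{\mathbb N}
\newcommand{\BQ}{\mathbb Q}

\theoremstyle{plain}
\newtheorem{itheorem}{Theorem}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{aproposition}{Proposition}[section]
\newtheorem{alemma}[aproposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{adefinition}[aproposition]{Definition}
\newtheorem{chunk}[aproposition]{}
\theoremstyle{remark}
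\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Growth rates of linear free resolutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which algebraic numbers with a single positive conjugate occur
as exponential growth rates of linear free resolutions over commutative graded
algebras. These rates are dense in $[1,\infty)$, so the curvature of modules
over local rings has no gap above $1$. We also construct modules whose Betti
numbers grow exponentially, yet decrease at all but an arbitrarily small
fraction of the steps. This gives negative answers, for modules of curvature
greater than $1$, to questions of Ramras and Avramov.
\end{abstract}

\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}

The subject of this paper is the rate at which infinite free resolutions
grow. For a finite module $M$ over a commutative noetherian local ring, with
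Betti numbers $\beta_n(M)$, that rate is measured by the \emph{curvature}
\[
\curv M:=\limsup_{n\to\infty}\beta_n(M)^{1/n}.
\]
It is a real number, and is at least $1$ unless $M$ has finite projective
dimension. Two basic problems are to find the values it takes, and to decide
how regularly the Betti numbers grow when it exceeds $1$. In particular, one
wants to know whether curvatures can accumulate at $1$, whether Betti
sequences are eventually non-decreasing \cite{Ra,Av1}, and whether the ratios
$\beta_{n+1}(M)/\beta_n(M)$ converge \cite[4.3.6]{Av2}.

We answer these three questions for modules of exponential growth. All our
examples are graded modules with linear resolutions over standard graded
algebras over an arbitrary field $k$. Localization at the irrelevant maximal
ideal does not change their Betti numbers.
\medskip

We first state the results, and then turn to their relation with the
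literature.
\medskip

The following statement is proved as Theorem~\ref{curvatures}.

\begin{itheorem}\label{icurv}
Let $\lambda>1$ be a real algebraic number that is the only positive root of
its minimal polynomial. The following conditions are equivalent.
\begin{enumerate}[\quad\rm(i)]
\item $\lambda$ is the curvature of a module with a linear resolution over a
standard graded $k$-algebra.
\item $\lambda$ is an algebraic integer, each conjugate $\mu$ of $\lambda$
satisfies $|\mu|\le\lambda$, and no conjugate is a real number less than $-1$.
\end{enumerate}
\end{itheorem}

Thus $\sqrt[3]2$ is the growth rate of a linear resolution, while $\sqrt2$ is
not. The numbers $m^{1/N}$, with $m\ge2$ an integer and $N$ odd, satisfy (ii)
and are dense in $[1,\infty)$. They can be realized by sequences that
oscillate; see Corollary~\ref{nogap}:

\begin{itheorem}\label{inogap}
For each integer $m\ge2$ and each odd $N\ge3$ there is a module $M$ with
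$\beta_{n+N}(M)=m\,\beta_n(M)>0$ for all $n\ge0$, such that
$\beta_{n+1}(M)/\beta_n(M)$ does not converge.

In particular, the curvatures of modules over local rings are dense in
$[1,\infty)$.
\end{itheorem}

The oscillation can be strong enough to overcome the growth at almost every
step, as we show in Theorem~\ref{decrease}:

\begin{itheorem}\label{idecrease}
For each $\varepsilon>0$ there are an integer $N$ and a module $M$ with
$\beta_{n+N}(M)=2\beta_n(M)>0$ for all $n\ge0$, such that
$\beta_{n+1}(M)<\beta_n(M)$ holds for all $n$ in at least $(1-\varepsilon)N$
consecutive residue classes modulo $N$.
\end{itheorem}

All three theorems are deduced in Section~\ref{sec:growth} from a realization
theorem for linear recurrences. We call a monic polynomial $f\in\BZ[t]$
\emph{admissible} if it has a simple positive root and its other real roots
lie in the interval $(-1,0)$. An explicit bound $D(f)$ is attached to such a
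polynomial in Definition~\ref{defadmissible}. Theorem~\ref{realization} reads
as follows.

\begin{itheorem}\label{irealization}
Let $A$ be a nonzero irreducible matrix in $\BN^{I\times I}$, where $I$ is a
finite set, and let $0\ne w\in\BN^I$ satisfy $f(A)w=0$ for an admissible
polynomial $f$.

For each integer $D$ with $D>D(f)$ and $D\ge|I|$ there are a standard graded
$k$-algebra $R$ and graded $R$-modules $M_i$, for $i\in I$, with linear
resolutions and
\[
\beta_n(M_i)=2\bigl(A^{n+D}(1+A)^Dw\bigr)_i\quad\text{for all }n\ge0.
\]
\end{itheorem}

To prove it we fix the ranks of the free modules first, and then look for a
ring. In Section~\ref{sec:recurrent} we introduce complexes that are generated
from a single map by the matrix $A$, and compute their homology over certain
polynomial rings, where they break up into Koszul complexes.

In Section~\ref{sec:exact} we construct a ring over which the only homology of
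our complex comes from the socle. Polynomial rings of various dimensions are
then attached to it as square-zero modules, in such a way that all homology
cancels. The cancellation is possible as soon as the dimensions match. That is
a question about multiples of $f$ with one change of sign, and it is settled
in Appendix~\ref{app:signs}.

Two limits of the method should be stated. The rings we obtain have depth $0$
and dimension $D$, so they are not Cohen--Macaulay. Also, numbers with
several positive conjugates are out of its reach. Some of them are curvatures,
for instance $(3+\sqrt5)/2$, and we do not determine which.
\medskip

It remains to place these results among earlier ones.
\medskip

The problems above are surveyed in \cite[\S4.3]{Av2}. Betti sequences of
exponential growth are known to be eventually increasing over several classes
of rings, including local rings whose maximal ideal has cube zero \cite{Le}
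and Golod rings \cite{Pe,Su}.

Lyle \cite[Theorem~B]{Ly} has recently shown that the limit superior in the
definition of $\lambda=\curv M$ is a limit, and that
$\beta_n(M)\ge a\lambda^n$ for some $a>0$ when $M$ has infinite projective
dimension. He also shows that $\beta_n(M)/\lambda^n$ can grow like a positive
power of $n$, which answers \cite[4.3.9]{Av2}, and he records the convergence
of consecutive ratios as open. By Theorem~\ref{inogap}, the sequence
$\beta_n(M)$ need not be asymptotic to $\alpha n^d\lambda^n$ for any $\alpha$
and $d$.

The preprint \cite{TP} treats the monotonicity of Betti numbers, and works
with periodic resolutions and Koszul complexes. We have seen only excerpts of
it, and none of its results is used here. Periodic resolutions have curvature
$1$, and we claim no priority for what Theorem~\ref{irealization} says in
that case.

Rings defined by generic matrices with zero product, and the removal of
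homology by adjoining elements, go back to Hochster \cite{Ho} and Bruns
\cite{Br}. Heitmann \cite{He} used a generic complex to disprove the rigidity
of Tor. The use of log-concave multiples to handle numbers with a single
positive conjugate is due to Handelman \cite{Ha}; Appendix~\ref{app:signs}
gives a quantitative variant. The passage from algebraic numbers to matrices
relies on theorems of Lind \cite{Li} and Boyd \cite{Bo}, recalled in
Appendix~\ref{app:perron}.

\section{Recurrent complexes}\label{sec:recurrent}

\emph{Throughout, $k$ is a field, tensor products are over $k$, and algebras
are commutative and $\BN$-graded, with $k$ in degree $0$. In this section and
the next, $I$ is a finite set and $A=(a_{ij})\in\BN^{I\times I}$ has no zero
column.}

\subsection{Recurrent differentials}

An \emph{$I$-space} is a family $V=(V_i)_{i\in I}$ of vector spaces. Maps of
$I$-spaces are taken componentwise. When all $V_i$ are finite-dimensional,
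$\dim V$ denotes the vector of their dimensions. Inequalities between vectors
are understood entrywise. Set
\[
(\sA V)_i:=\bigoplus_{j\in I}V_j^{\oplus a_{ij}}.
\]
The functor $\sA$ is exact and commutes with tensor products by vector spaces.
One has $\dim\sA V=A\dim V$, and $\sA V=0$ implies $V=0$.

\begin{definition}
Let $V$ be a finite-dimensional $I$-space and $R$ an algebra. A
\emph{recurrent differential} on $V$ over $R$ is an element
$\delta\in\Hom(\sA V,V)\otimes R_1$ such that $\delta\circ\sA\delta=0$ in
$\Hom(\sA^2V,V)\otimes R_2$.
\end{definition}

Such a $\delta$ defines, for each graded $R$-module $X$, a complex
\[
T(X):=\quad\cdots\xrightarrow{\ \sA^2\delta\ }\sA^2V\otimes X
\xrightarrow{\ \sA\delta\ }\sA V\otimes X\xrightarrow{\ \delta\ }V\otimes X
\longrightarrow0,
\]
whose homology we write as $H_n(X)$. The elements of $\sA^nV\otimes X_j$ are
said to have \emph{weight} $j$. The differential raises weights by one, and so
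do the connecting maps associated with exact sequences of graded modules.
Since $\sA$ is exact, one has
\begin{equation}\label{shift}
H_{n+1}(X)=\sA H_n(X)\quad\text{for all }n\ge1.
\end{equation}

\begin{lemma}\label{resolution}
If $H_2(R)=0$, then $H_n(R)=0$ for all $n\ge1$. In that case the component
$T(R)_i$ is a linear minimal free resolution of $M_i:=H_0(R)_i$, and
$\beta_n(M_i)=(A^n\dim V)_i$.
\end{lemma}

\begin{proof}
Formula \eqref{shift} gives $H_1(R)=0$, and then $H_n(R)=0$ for all $n\ge1$.
The entries of the differentials lie in $R_1$.
\end{proof}

\subsection{Koszul blocks}\label{blocks}

Fix an integer $D\ge1$ and a finite-dimensional $I$-space $W$, and set
$w:=\dim W$.

Put $P:=k[x_1,\dots,x_D]$ and $P_e:=P/(x_{e+1},\dots,x_D)$ for $0\le e\le D$,
so that $P_0=k$ and $P_D=P$. With $\xi_1,\dots,\xi_D$ exterior variables, set
\[
L^e:=\bigoplus_{j=0}^{D-e}\bw^j(\xi_{e+1},\dots,\xi_D)\otimes\sA^{D-j}W,
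\qquad J^e:=\sA^DL^e,\qquad V:=J^0.
\]
For $e\le d$ the $I$-space $L^d$ is a direct summand of $L^e$. One has
\begin{equation}\label{dimensions}
\ell_e:=\dim L^e=A^e(1+A)^{D-e}w\quad\text{and}\quad\dim J^e=A^D\ell_e.
\end{equation}
Separating the first $e$ exterior variables from the others gives a
decomposition
\begin{equation}\label{split}
V=\bigoplus_{i=0}^e\bw^i(\xi_1,\dots,\xi_e)\otimes\sA^{D-i}L^e,
\end{equation}
in which the summand with $i=0$ is $J^e$.

The left derivative with respect to $\xi_l$ defines a map
$\partial_l\colon\sA V\to V$. The element $\partial:=\sum_l\partial_l\otimes x_l$
is a recurrent differential over $P$.

\begin{lemma}\label{koszul}
For the differential $\partial$ and each $n\ge1$, the inclusion
$\sA^nJ^e\otimes1\subseteq\sA^nV\otimes P_e$ induces an isomorphism
$\sA^nJ^e\cong H_n(P_e)$.
\end{lemma}

\begin{proof}
By \eqref{split}, the term of $T(P_e)$ in degree $n$ is the sum of the spaces
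\[
\bw^i(\xi_1,\dots,\xi_e)\otimes\sA^{n+D-i}L^e\otimes P_e.
\]
The differential lowers $n$ and $i$ by one, and so preserves the exponent
$q=n+D-i$. For fixed $q$ one obtains the part in degrees $n\ge0$ of a shift of
the Koszul complex on $x_1,\dots,x_e$ over $P_e$, tensored with $\sA^qL^e$.
That Koszul complex resolves $k$. Hence homology in a degree $n\ge1$ occurs
only for $i=0$, and equals $\sA^{n+D}L^e=\sA^nJ^e$.
\end{proof}

We need a supply of operators that anticommute with the first few
$\partial_l$. Set
\[
Z_e:=\{\,z\in\Hom(\sA V,V)\mid
z\circ\sA\partial_l+\partial_l\circ\sA z=0\ \text{ for }1\le l\le e\,\}.
\]
In particular, $Z_0=\Hom(\sA V,V)$.

\begin{lemma}\label{operators}
For $e\le d$ and each map $\gamma\colon\sA L^d\to L^e$ there is a $z\in Z_e$
whose restriction to $\sA J^d$ is the map $\sA^D\gamma\colon\sA J^d\to J^e$.
\end{lemma}

\begin{proof}
Extend $\gamma$ to a map $g\colon\sA L^e\to L^e$. In terms of \eqref{split},
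let $z$ act on $\bw^i\otimes\sA^{D-i+1}L^e$ as $(-1)^i\otimes\sA^{D-i}g$.
For $l\le e$, on the summand $\bw^i\otimes\sA^{D-i+2}L^e$ of $\sA^2V$ the maps
$z\circ\sA\partial_l$ and $\partial_l\circ\sA z$ are equal to
$(\partial/\partial\xi_l)\otimes\sA^{D-i+1}g$ multiplied by $(-1)^{i-1}$ and by
$(-1)^i$, respectively. Thus $z$ lies in $Z_e$. The summand with $i=0$ gives
the stated restriction.
\end{proof}

\subsection{Generic differentials}

We say that $A$ is \emph{tripartite} if $I$ is partitioned into classes
indexed by $\BZ/3$, in such a way that $a_{ij}\ne0$ only when the class of $j$
follows the class of $i$.

\begin{lemma}\label{generic}
Assume that $A$ is tripartite and that $\dim V_i\ge2$ for all $i$. Let $E$ be a
finite-dimensional vector space and $\delta\in\Hom(\sA V,V)\otimes E$ an
element whose matrix entries are linearly independent in $E$. Let $S$ be the
quotient of\/ $\Sym(E)$ by the entries of $\delta\circ\sA\delta$.

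Then $H_1(S)$ vanishes in weights $0$ and $1$.
\end{lemma}

\begin{proof}
View $A$ as a quiver with $a_{ij}$ arrows from $j$ to $i$. Write $s(a)$ and
$t(a)$ for the source and the target of an arrow $a$, and give $a$ the class
of $t(a)$. The element $\delta$ is then a family of matrices $X_a$ of
independent variables, of size $\dim V_{t(a)}\times\dim V_{s(a)}$. The
relations of $S$ are the entries of the products $X_aX_b$ with $s(a)=t(b)$.

The assertion in weight $0$ holds because the entries are independent.

Complete the variables to a basis of $E$. Grade $\Sym(E)$ by $\BZ^4$, using
one coordinate for each class of arrows and one for the added variables. Each
relation is bilinear in the variables of two consecutive classes.

Fix $i\in I$, of class $c$. A cycle of weight $1$ in the component $i$ is a
family $u=(u_a)_{t(a)=i}$ of columns of linear forms, such that for each row
index $\alpha$ the quadric
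\[
F_\alpha:=\sum_{t(a)=i}\sum_\beta(X_a)_{\alpha\beta}\,u_{a,\beta}
\]
is a linear combination of relations. We may assume that $u$ is homogeneous
for the $\BZ^4$-grading. There are three cases.

Suppose that $u$ involves only variables of class $c$, or only added
variables. No relation has the multidegree of $F_\alpha$, so $F_\alpha=0$ in
$\Sym(E)$. The syzygies of distinct variables are Koszul syzygies, so each
$u_{a,\beta}$ is a combination of variables from the rows with index $\alpha$.
There are at least two values of $\alpha$, so $u=0$.

Suppose that $u$ has class $c+1$. Fix $\alpha$, and write
\[
F_\alpha=\sum\nu_{a',b,\alpha',\gamma}\,(X_{a'}X_b)_{\alpha'\gamma}
\]
with $a'$ of class $c$ and with scalar coefficients. Comparison of the
coefficients of the variable $(X_a)_{\alpha\beta}$ gives
$u_{a,\beta}=\sum_{b,\gamma}\nu_{a,b,\alpha,\gamma}(X_b)_{\beta\gamma}$.
This says that $u$ is a boundary.

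Suppose that $u$ has class $c-1$. Fix $\alpha$, and write
\[
F_\alpha=\sum\nu_{b,a',\epsilon,\beta'}\,(X_bX_{a'})_{\epsilon\beta'}
\]
with $a'$ of class $c$. Given $a'$, choose a row index $\alpha'$ of $X_{a'}$,
with $\alpha'\ne\alpha$ in case $t(a')=i$. The variable
$(X_{a'})_{\alpha'\beta'}$ does not occur in $F_\alpha$. Its coefficient on the
right is $\sum_{b,\epsilon}\nu_{b,a',\epsilon,\beta'}(X_b)_{\epsilon\alpha'}$.
Hence all the coefficients $\nu$ vanish. It follows that $F_\alpha=0$ in
$\Sym(E)$, and so $u=0$.
\end{proof}

\section{Making a recurrent complex exact}\label{sec:exact}

\emph{We keep the notation of \S\ref{blocks}. Up to the end of
\S\ref{attaching} we assume that $A$ is tripartite and that $\dim V_i\ge2$ for
all $i$, and we fix an integer $p$ with $0\le p\le D$.}

\subsection{A first-order neighborhood}

Form the graded $P$-module and the trivial extension
\[
Y:=\bigoplus_{e=0}^pZ_e^*\otimes P_e(-1)\quad\text{and}\quad C:=P\ltimes Y.
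\]
The algebra $C$ is generated by $C_1$. Let $\zeta_e\in Z_e\otimes Z_e^*$ be the
canonical element, and set
\[
\delta:=\partial+\sum_{e=0}^p\zeta_e\ \in\ \Hom(\sA V,V)\otimes C_1.
\]

This is a recurrent differential over $C$. Indeed, $\partial$ is one, and
$Y^2=0$. The mixed terms involving $x_l$ and $\zeta_e$ vanish for $l\le e$ by
the definition of $Z_e$, and for $l>e$ because $x_lP_e=0$. The entries of
$\delta$ are linearly independent, since those of $\zeta_0$ are.

On a module over $C/Y=P$ the differential $\delta$ acts as $\partial$, so
Lemma~\ref{koszul} applies to it.

\begin{lemma}\label{homologyC}
For $n\ge1$ the space $H_n(C)$ is concentrated in weight $1$, and
\[
\dim H_1(C)=\sum_{e=0}^p(\dim_kZ_e)\,A\dim J^e-A^2\dim J^D.
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{koszul}, the space $H_n(P)=\sA^nJ^D$ lies in weight $0$, and
$H_n(Y)=\bigoplus_eZ_e^*\otimes\sA^nJ^e$ lies in weight $1$. The independence
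of the entries of $\delta$, together with \eqref{shift}, shows that $H_n(C)$
vanishes in weight $0$. Thus the exact sequence $0\to Y\to C\to P\to0$ yields
exact sequences
\[
0\longrightarrow H_{n+1}(P)\longrightarrow H_n(Y)\longrightarrow H_n(C)
\longrightarrow0.\qedhere
\]
\end{proof}

\subsection{Moving homology into the socle}

Let $S$ be the quotient of $\Sym(C_1)$ by the entries of
$\delta\circ\sA\delta$. It maps onto $C$, and the kernel $\mathfrak K$ of this
map vanishes in degrees $0$ and $1$. Set
\[
B:=S/\mathfrak K_{\ge3}\quad\text{and}\quad K:=\mathfrak K_2.
\]
Then $\delta$ is a recurrent differential over $B$. One has $B_j=S_j$ for
$j\le2$, and there is an exact sequence
\begin{equation}\label{KBC}
0\longrightarrow K\longrightarrow B\longrightarrow C\longrightarrow0
\quad\text{with}\quad B_{\ge1}K=0.
\end{equation}
Define a polynomial with integer coefficients by
\[
q(t):=(\dim_kK)(1+t)^D-\sum_{e=0}^p(\dim_kZ_e)\,t^{e+1}(1+t)^{D-e}+t^{D+2}.
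\]

\begin{proposition}\label{homologyB}
There is a quotient $Q$ of the $I$-space $V\otimes K$, with
$\dim Q=A^Dq(A)w$, such that for each $n\ge1$ the inclusion
$\sA^nV\otimes K\subseteq\sA^nV\otimes B$ induces an isomorphism
$\sA^nQ\cong H_n(B)$.
\end{proposition}

\begin{proof}
Since $B$ and $S$ agree in degrees up to $2$, Lemma~\ref{generic} and
\eqref{shift} show that $H_n(B)$ vanishes in weights $0$ and $1$ for all
$n\ge1$. By Lemma~\ref{homologyC}, the maps $H_n(B)\to H_n(C)$ are therefore
zero for $n\ge1$.

The complex $T(K)$ has zero differential. It follows that the connecting map
$\kappa\colon H_1(C)\to V\otimes K$ of \eqref{KBC} is injective, and that for
$n\ge1$ there are exact sequences
\[
0\longrightarrow\sA^nH_1(C)\xrightarrow{\ \sA^n\kappa\ }\sA^nV\otimes K
\longrightarrow H_n(B)\longrightarrow0.
\]
Take $Q:=\Coker\kappa$. Its dimension is given by Lemma~\ref{homologyC} and
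\eqref{dimensions}.
\end{proof}

\subsection{Attaching blocks}\label{attaching}

The remaining homology is cancelled by means of copies of the modules $P_e$.

\begin{proposition}\label{closure}
Let $\sigma_p,\dots,\sigma_D$ and $\tau_0,\dots,\tau_p$ be non-negative
integers such that
\begin{equation}\label{balance}
\sum_{d=p}^D\sigma_dA\ell_d=\sum_{e=0}^p\tau_e\ell_e+q(A)w
\quad\text{and}\quad\tau_0\ell_0+q(A)w\ge0.
\end{equation}
There is then a standard graded algebra $R$, containing $B$ as a graded
subalgebra, such that $H_n(R)=0$ for all $n\ge1$.
\end{proposition}

\begin{proof}
Set
\[
F:=\bigoplus_{d=p}^DP_d(-1)^{\sigma_d}\quad\text{and}\quad
G:=\bigoplus_{e=0}^pP_e(-2)^{\tau_e}.
\]
We call the standard generators $v$ of $F$ \emph{sources}, and the standard
generators $v'$ of $G$ \emph{targets}. Write $d(v)$ and $e(v')$ for their
types, so that $e(v')\le p\le d(v)$. Let $K^\circ$ be a second copy of $K$,
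and treat the elements of a basis of $K^\circ$ as further targets, of type $0$.

\smallskip\noindent\emph{Choice of operators.}
By \eqref{balance} one has $\sum_d\sigma_dA\ell_d\ge\sum_{e\ge1}\tau_e\ell_e$.
Hence there is a surjection of $I$-spaces
\[
\gamma\colon\bigoplus_v\sA L^{d(v)}\longrightarrow
\bigoplus_{e(v')\ge1}L^{e(v')}.
\]
Again by \eqref{balance}, the kernel of $\sA^D\gamma$ has dimension
\[
A^D\bigl(\tau_0\ell_0+q(A)w\bigr)=\dim(V^{\tau_0}\oplus Q).
\]
Choose a map
\[
\eta\colon\bigoplus_v\sA J^{d(v)}\longrightarrow V^{\tau_0}\oplus(V\otimes K)
\]
that induces an isomorphism from this kernel onto $V^{\tau_0}\oplus Q$. The
maps $\sA^D\gamma$ and $\eta$ together induce an isomorphism
\begin{equation}\label{psi}
\psi\colon\bigoplus_v\sA J^{d(v)}\xrightarrow{\ \cong\ }
Q\oplus\bigoplus_{v'\in G}J^{e(v')}.
\end{equation}

For each source $v$ and each target $v'$, including those in $K^\circ$, choose
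an operator $z_{vv'}\in Z_{e(v')}$ whose restriction to $\sA J^{d(v)}$ is the
corresponding component of $\sA^D\gamma$ or of $\eta$. For $e(v')\ge1$ this is
possible by Lemma~\ref{operators}. For $e(v')=0$ it is possible because
$Z_0=\Hom(\sA V,V)$.

\smallskip\noindent\emph{The ring.}
We make the $P$-module $X:=F\oplus G\oplus K^\circ$ into a graded $C$-module.
Let $Y$ annihilate $G\oplus K^\circ$. For $\varphi\in Z_e^*$, $a\in P_e$ and
$b\in P_{d(v)}$, set
\[
(\varphi\otimes a)\cdot bv:=\sum_{e(v')=e}\varphi(z_{vv'})\,a\bar b\,v',
\]
where $\bar b$ is the image of $b$ in $P_e$. This is defined because
$e\le d(v)$. It is $P$-bilinear, and the product of any two elements of $Y$
acts as zero, so $X$ is a $C$-module. For $u\in\sA J^{d(v)}$ one gets
\begin{equation}\label{action}
\delta(u\otimes v)=\sum_{v'}z_{vv'}(u)\otimes v'.
\end{equation}

Regard $X$ as a $B$-module through $B\to C$. In the trivial extension
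$B\ltimes X$, both $K$ and $K^\circ$ are annihilated by all elements of
positive degree. Hence the elements $(a,-a^\circ)$, with $a\in K$, form a
graded ideal. Let $R$ be the quotient of $B\ltimes X$ by that ideal. It is a
finitely generated graded algebra that contains $B$, and there is an exact
sequence of graded $B$-modules
\begin{equation}\label{BRF}
0\longrightarrow B\oplus G\longrightarrow R\longrightarrow F\longrightarrow0.
\end{equation}

\smallskip\noindent\emph{Exactness.}
By Lemma~\ref{koszul} and Proposition~\ref{homologyB}, for $n\ge1$ one has
\[
H_{n+1}(F)=\sA^n\Bigl(\bigoplus_v\sA J^{d(v)}\Bigr)\quad\text{and}\quad
H_n(B\oplus G)=\sA^n\Bigl(Q\oplus\bigoplus_{v'\in G}J^{e(v')}\Bigr).
\]
Formula \eqref{action} identifies the connecting map of \eqref{BRF} between
these spaces with $\sA^n\psi$. By \eqref{psi} it is bijective. The cases $n=1$
and $n=2$ give $H_2(R)=0$, and Lemma~\ref{resolution} gives $H_n(R)=0$ for all
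$n\ge1$.

\smallskip\noindent\emph{Generation in degree one.}
The algebra $R$ is generated by $R_1$ and the targets $v'\in G$. The space
$\sA J^{e(v')}$ is nonzero, since $w\ne0$ and $A$ has no zero column. For a
nonzero element $u$ of it, $u\otimes v'$ is a cycle of weight $2$. It is
therefore a boundary, and so lies in $\sA V\otimes R_1R_1$. Thus $v'$ is in
$R_1R_1$.
\end{proof}

\subsection{The realization theorem}

We now remove the auxiliary hypotheses and solve \eqref{balance}.

\begin{theorem}\label{realization}
Let $A\in\BN^{I\times I}$ be nonzero and irreducible, and let $0\ne w\in\BN^I$
satisfy $f(A)w=0$ for an admissible polynomial $f$.

For each integer $D$ with $D>D(f)$ and $D\ge|I|$ there are a standard graded
$k$-algebra $R$ and graded $R$-modules $M_i$, for $i\in I$, with linear
resolutions and
\[
\beta_n(M_i)=2\bigl(A^{n+D}(1+A)^Dw\bigr)_i\quad\text{for all }n\ge0.
\]
\end{theorem}

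\begin{proof}
The matrix $A$ has no zero row or column, and all entries of $(1+A)^Dw$ are
positive, because $A$ is irreducible and $D\ge|I|$. Apart from $f(A)w=0$,
these are the only properties of $A$ and $w$ that we use.

Let $A'$ be the matrix indexed by $I\times\BZ/3$ that has $a_{ij}$ in the
positions $((i,c),(j,c+1))$ and $0$ elsewhere, and set $w'_{(i,c)}:=2w_i$. For
every polynomial $g$ one has $(g(A')w')_{(i,c)}=2(g(A)w)_i$. We may therefore
replace $(A,w)$ by $(A',w')$ and drop the factor $2$ from the assertion. Now
$A$ is tripartite. For an $I$-space $W$ of dimension $w$, all entries of
$\ell_0=(1+A)^Dw$ and of $\dim V=A^D\ell_0$ are at least $2$.

Proposition~\ref{signs} provides an integer $p$ and \emph{positive} integers
$\sigma^+_d$ and $\tau^+_e$ such that
\[
\sum_{d=p}^D\sigma^+_d\,t^{d+1}(1+t)^{D-d}
-\sum_{e=0}^p\tau^+_e\,t^e(1+t)^{D-e}\equiv0\pmod f.
\]
Use this $p$ to construct $B$ and $q$.

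The polynomials $t^e(1+t)^{D-e}$ for $0\le e\le p$ and $t^{d+1}(1+t)^{D-d}$
for $p\le d\le D$ have degree at most $D+1$. Their terms of lowest degree are
$1,t,\dots,t^{D+1}$. Hence they form a basis of the group of integer
polynomials of degree at most $D+1$. Since $f$ is monic and
$\deg f\le D(f)+1\le D+1$, there are integers $\sigma_d$ and $\tau_e$ with
\[
\sum_{d=p}^D\sigma_d\,t^{d+1}(1+t)^{D-d}
-\sum_{e=0}^p\tau_e\,t^e(1+t)^{D-e}\equiv q(t)\pmod f.
\]
Add a large multiple of $(\sigma^+,\tau^+)$ to $(\sigma,\tau)$. This preserves
the congruence, makes all $\sigma_d$ and $\tau_e$ positive, and ensures
$\tau_0\ell_0+q(A)w\ge0$. Evaluating at $A$ and applying the result to $w$, one
obtains \eqref{balance}. Proposition~\ref{closure} and Lemma~\ref{resolution}
finish the proof.
\end{proof}

\begin{remark}
The ring $R$ has $P$ as its reduced quotient, and the targets of type $0$ lie
in its socle. So it has dimension $D$ and depth $0$.
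\end{remark}

\section{Growth of Betti numbers}\label{sec:growth}

\emph{In this section modules are finitely generated and graded, and algebras
are standard graded over $k$.}

\subsection{Curvature}

We begin with the arithmetic of growth rates.

\begin{theorem}\label{curvatures}
For a real number $\lambda>1$, consider the following conditions.
\begin{enumerate}[\quad\rm(i)]
\item $\lambda$ is the curvature of a module with a linear resolution.
\item $\lambda$ is an algebraic integer, each conjugate $\mu$ of $\lambda$
satisfies $|\mu|\le\lambda$, and no conjugate is a real number less than $-1$.
\end{enumerate}
Condition {\rm(i)} implies {\rm(ii)}. The converse holds when $\lambda$ has no
positive conjugate other than itself.
\end{theorem}

\begin{proof}
(i)${}\Rightarrow{}$(ii). Let $M$ be an $R$-module of curvature $\lambda$ with
a linear resolution; we may assume that it is generated in degree $0$. In
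terms of the Hilbert series $h_M$ and $h_R$ one has
\[
\sum_{n\ge0}\beta_n(M)\,t^n=h_M(-t)/h_R(-t).
\]
This is a rational function, and its coefficients are non-negative integers.
By \ref{fatou}, the number $\lambda$ is an algebraic integer, and $1/\mu$ is a
pole for each conjugate $\mu$ of $\lambda$. The radius of convergence is
$1/\lambda$, so $|\mu|\le\lambda$.

If $\mu<-1$, then $-1/\mu$ is a pole of $h_M/h_R$ in the interval $(0,1)$. That
is impossible, because both series converge on this interval and $h_R$ is
positive there.

(ii)${}\Rightarrow{}$(i). Assume that $\lambda$ has no other positive
conjugate. Its minimal polynomial $f$ is irreducible, so it has neither $0$
nor $-1$ as a root. Hence $f$ is admissible.

By \ref{lind} there is an irreducible matrix $A\in\BN^{I\times I}$ with
spectral radius $\lambda$. It has an eigenvector $u$ for $\lambda$ with
positive entries. The kernel of $f(A)$ is defined over $\BQ$ and contains $u$,
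so it contains a vector $w$ whose entries are positive integers.

Apply Theorem~\ref{realization} to $A$ and $w$. Since $w$ lies between two
positive multiples of $u$, the numbers $\beta_n(M_i)$ lie between two positive
multiples of $\lambda^n$. Thus $\curv M_i=\lambda$.
\end{proof}

\subsection{Oscillation}

Fix an odd integer $N\ge3$ and an integer $m\ge2$, and set
$\lambda:=m^{1/N}$.

\begin{proposition}\label{periodic}
Let $(w_n)_{n\ge0}$ be a nonzero sequence in $\BN$ with $w_{n+N}=mw_n$ for all
$n$. For each integer $D\ge4(1+\lambda)N(1+\log N)$ there is a module $M$ with
a linear resolution and
\[
\beta_n(M)=2\sum_{i=0}^D\binom Di\,w_{n+D+i}\quad\text{for all }n\ge0.
\]
\end{proposition}

\begin{proof}
Let $A$ be the irreducible matrix given by
\[
A(u_0,\dots,u_{N-1})=(u_1,\dots,u_{N-1},mu_0).
\]
For $w=(w_0,\dots,w_{N-1})$ one has $(A^nw)_0=w_n$. The polynomial $f=t^N-m$
annihilates $A$, and it is admissible because $N$ is odd.

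For a root $\mu=\lambda\exp(2\pi\mathrm ij/N)$ of $f$ with $0<j<N$, one has
\[
|\arg(1+1/\mu)|\ge\frac{|\operatorname{Im}(1+1/\mu)|}{|1+1/\mu|}
\ge\frac{|\sin(2\pi j/N)|}{1+\lambda}.
\]
As $N$ is odd, the numbers $|\sin(2\pi j/N)|$ are the numbers $\sin(\pi i/N)$
with $1\le i\le(N-1)/2$, each taken twice. Since $\sin(\pi i/N)\ge2i/N$ in
this range, one gets
\[
D(f)\le\pi(1+\lambda)N(1+\log N)<D.
\]
Also $D\ge N$, so Theorem~\ref{realization} applies. Take $M=M_0$.
\end{proof}

In this situation $\beta_{n+N}(M)=m\beta_n(M)>0$ for all $n$, so
$\curv M=\lambda$.

\begin{corollary}\label{nogap}
There is a module $M$ with $\beta_{n+N}(M)=m\beta_n(M)>0$ for all $n\ge0$, such
that both $\beta_n(M)/\lambda^n$ and $\beta_{n+1}(M)/\beta_n(M)$ are periodic
and not constant.

In particular, the curvatures of modules over local rings are dense in
$[1,\infty)$.
\end{corollary}

\begin{proof}
Take $w_n=\lambda^n$ when $N$ divides $n$, and $w_n=0$ otherwise. Thus
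$w_n=N^{-1}\sum_\mu\mu^n$, where $\mu$ runs over the roots of $t^N-m$. The
module given by Proposition~\ref{periodic} satisfies
\[
\beta_n(M)=\frac2N\sum_\mu\mu^D(1+\mu)^D\,\mu^n.
\]
None of the coefficients $\mu^D(1+\mu)^D$ is zero, so this sequence is not a
geometric progression. The first assertion follows.

For fixed $N$, consecutive numbers $m^{1/N}$ differ by a factor of at most
$2^{1/N}$. This gives the second assertion.
\end{proof}

\begin{theorem}\label{decrease}
For each $\varepsilon>0$ and every sufficiently large odd $N$, there is a
module $M$ with a linear resolution and $\beta_{n+N}(M)=2\beta_n(M)>0$ for all
$n\ge0$, such that $\beta_{n+1}(M)<\beta_n(M)$ for all $n$ in at least
$(1-\varepsilon)N$ consecutive residue classes modulo $N$.
\end{theorem}

\begin{proof}
We may assume $\varepsilon<1$. Set $\eta:=\varepsilon/3$ and $m:=2$, and choose
an even integer $D$ with
\[
12N(1+\log N)\le D\le13N(1+\log N).
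\]
For $j\in\BZ$ and $0\le r<N$, set $w_{jN+r}:=2^j(2N-r)$. Let $M$ be the module
that Proposition~\ref{periodic} attaches to $(w_n)_{n\ge0}$. The differences
$\Delta_l:=w_{l+1}-w_l$ are given by
\[
\Delta_{jN+r}=-2^j\quad\text{for }r\ne N-1,\qquad
\Delta_{jN+N-1}=2^j(3N-1).
\]

Let $s$ be the remainder of $n+3D/2$ modulo $N$. Then
$\beta_{n+1}(M)-\beta_n(M)$ is a positive multiple of
\[
\Sigma:=\sum_{x\in\BZ}\binom D{D/2+x}\Delta_{s+x}.
\]
Suppose that $\eta N\le s+1\le(1-\eta)N$. When $N$ is large, this holds for at
least $(1-\varepsilon)N$ consecutive values of $s$. We show that $\Sigma<0$.

For $0\le x\le D/2$ one has
\[
\binom D{D/2\pm x}\Big/\binom D{D/2}
=\prod_{i=0}^{x-1}\Bigl(1-\frac{2i+1}{D/2+i+1}\Bigr)\le\exp(-x^2/D).
\]
The term of $\Sigma$ with $x=0$ is $-\binom D{D/2}$. Positive terms occur only
for $x=jN-1-s$ with $j\in\BZ$, and then $\Delta_{s+x}\le3N\cdot2^{j-1}$. Set
$y=j$ if $j\ge1$, and $y=1-j$ if $j\le0$. In both cases $|x|\ge\eta Ny$ and
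$2^{j-1}\le2^y$. Therefore
\[
\Sigma\Big/\binom D{D/2}\le-1+6N\sum_{y\ge1}2^y\exp(-\eta^2y^2N^2/D).
\]
Since $N^2/D\ge N/(13(1+\log N))$, the right side is negative for all large
$N$.
\end{proof}

\section*{Background}

The two appendices contain the facts about polynomials and algebraic numbers
that were used above. They do not depend on the preceding sections.

\appendix

\section{Multiples with one change of sign}\label{app:signs}

\begin{adefinition}\label{defadmissible}
A monic polynomial $f\in\BZ[t]$ is \emph{admissible} if it has a simple root
$\lambda>0$ and all its other real roots lie in $(-1,0)$.

For each root $\mu\ne\lambda$, the number $1+1/\mu$ then lies outside
$[0,\infty)$. With arguments taken in $(-\pi,\pi]$, and roots counted with
multiplicity, set
\[
D(f):=\sum_{\mu\ne\lambda}\frac{\pi}{|\arg(1+1/\mu)|}.
\]
Each term is at least $1$, so $D(f)\ge\deg f-1$.
\end{adefinition}

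We call a real polynomial $\sum_{i=0}^L\phi_iy^i$ \emph{log-concave} if all
$\phi_i$ are positive and $\phi_i^2\ge\phi_{i-1}\phi_{i+1}$ for $0<i<L$. This
property is preserved under products \cite[Proposition~2]{St}, and under the
substitutions $y\mapsto ry$ with $r>0$.

\begin{alemma}\label{trapezoid}
For $r>0$ and $0<\theta<\pi$, there is a log-concave polynomial of degree less
than $2\pi/\theta$ that vanishes at $re^{\pm\mathrm i\theta}$.
\end{alemma}

\begin{proof}
We may assume $r=1$. Choose the integer $L$ with
$L\theta<2\pi\le(L+1)\theta$; it is at least $2$. Consider
\[
\Phi_\alpha(y):=\alpha(1+y^L)+y+\dots+y^{L-1}.
\]
The number $e^{-\mathrm iL\theta/2}\,\Phi_\alpha(e^{\mathrm i\theta})$ is real.
For $\alpha=0$ it equals $\sin((L-1)\theta/2)/\sin(\theta/2)$, which is
positive. For $\alpha=1$ it equals $\sin((L+1)\theta/2)/\sin(\theta/2)$, which
is not. So it vanishes for some $\alpha\in(0,1]$, and for such an $\alpha$ the
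polynomial $\Phi_\alpha$ is log-concave.
\end{proof}

\begin{aproposition}\label{signs}
Let $f$ be admissible and let $D>D(f)$ be an integer. There exist an integer
$p$ with $0\le p\le D$, and positive integers $\sigma_p,\dots,\sigma_D$ and
$\tau_0,\dots,\tau_p$, such that $f$ divides
\[
\sum_{d=p}^D\sigma_d\,t^{d+1}(1+t)^{D-d}-\sum_{e=0}^p\tau_e\,t^e(1+t)^{D-e}.
\]
\end{aproposition}

\begin{proof}
Set $y_\mu:=1+1/\mu$ for each root $\mu$ of $f$, and
$\tilde f(y):=\prod_\mu(y-y_\mu)\in\BQ[y]$. Note that $y_\lambda>1$.

For each real root $\mu\ne\lambda$ the polynomial $y-y_\mu$ is log-concave.
Multiply these polynomials together with those given by
Lemma~\ref{trapezoid} for the pairs of non-real roots. The result is a
log-concave polynomial of degree at most $D(f)$ that is divisible by
$\tilde f/(y-y_\lambda)$. Multiplying it by a power of $1+y$, we obtain one of
degree $D-1$; call it $\Phi_1$.

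Consider any log-concave polynomial $\Phi=\sum_{i=0}^L\phi_iy^i$, and write
\[
(y_\lambda-y)\Phi=\sum_{i=0}^{L+1}g_iy^i\quad\text{and}\quad
T_j:=\sum_{i\ge j}g_i.
\]
One has $g_i=y_\lambda\phi_i-\phi_{i-1}$, and the ratios $\phi_{i-1}/\phi_i$ do
not decrease. So the $g_i$ are first positive, then possibly zero, and then
negative, with $g_0>0>g_{L+1}$. Moreover $T_0=(y_\lambda-1)\Phi(1)>0$. The
sequence $T_0,\dots,T_{L+1}$ decreases strictly as long as the $g_i$ are
positive, and is negative from then on. In particular, at most one of these
numbers vanishes.

Multiplying $\Phi_1$ by $1+\epsilon y$ replaces its sums $T_j$, for $j\ge1$, by
$T_j+\epsilon T_{j-1}$. Hence there is an $\epsilon>0$ such that, for
$\Phi:=(1+\epsilon y)\Phi_1$, none of $T_0,\dots,T_{D+1}$ is zero. From now on
$g_i$ and $T_j$ refer to this $\Phi$.

Let $h$ be the largest index with $T_h>0$; then $h\le D$. One has $T_j<0$ for
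$h<j\le D+1$. Also $g_h=T_h-T_{h+1}>0$, whence $g_j>0$ for all $j\le h$.
Summation by parts gives
\[
(y_\lambda-y)\Phi=\sum_{j<h}g_jy^j+T_hy^h+\sum_{j=h}^DT_{j+1}(y-1)y^j.
\]
With $p:=D-h$, we have thus found a real multiple of $\tilde f$ of the form
\[
\tilde G(y)=\sum_{d=p}^D\sigma_d\,y^{D-d}-\sum_{e=0}^p\tau_e\,(y-1)y^{D-e},
\]
in which all $\sigma_d$ and $\tau_e$ are positive.

The polynomials that appear in this expression form a basis of the rational
polynomials of degree at most $D+1$, and positivity of the coefficients is an
open condition. By perturbing $\tilde G/\tilde f$ and clearing denominators, we
may therefore assume that the $\sigma_d$ and $\tau_e$ are positive integers.

The polynomial in the statement is $t^{D+1}\tilde G(1+1/t)$. It is divisible
by $t^{\deg f}\tilde f(1+1/t)=\prod_\mu(1-t/\mu)$, which is a nonzero constant
multiple of $f$. As $f$ is monic, the quotient by $f$ has integer
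coefficients.
\end{proof}

\section{Perron numbers}\label{app:perron}

\begin{chunk}\label{fatou}
Let $F$ be a rational power series with non-negative integer coefficients and
finite radius of convergence $1/\lambda$. By Pringsheim's theorem, $1/\lambda$
is a pole of $F$. By Fatou's lemma, $F$ is a quotient of coprime integer
polynomials whose denominator has constant term $1$. Hence $\lambda$ is an
algebraic integer, and the inverse of each of its conjugates is a pole of $F$.
\end{chunk}

\begin{chunk}\label{lind}
A \emph{Perron number} is a real algebraic integer that is at least $1$ and
exceeds the absolute values of its other conjugates. Lind
\cite[Theorem~1]{Li} proves that each Perron number is the spectral radius of
a primitive matrix with entries in $\BN$.

Boyd \cite{Bo} proves that if an irreducible integer polynomial has exactly
$r$ roots of maximal absolute value, one of which is real, then it is a
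polynomial in $t^r$.

Now let $\lambda>1$ be an algebraic integer whose conjugates all have absolute
value at most $\lambda$. By Boyd's theorem, some power $\lambda^r$ is a Perron
number, and so it is the spectral radius of a primitive matrix $A_0$ with
entries in $\BN$. The block-cyclic matrix made of one block $A_0$ and $r-1$
identity blocks is irreducible, has entries in $\BN$, and has spectral radius
$\lambda$.
\end{chunk}

\end{document}
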